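\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\proofheading}[1]{\par\smallskip\noindent\textit{#1.}\ }
\newcommand{\proofqed}{\unskip\nobreak\hfill\ensuremath{\Box}\par\medskip}
\title{Non-Uniqueness of Classical Solutions for Compressible Liquids\\ under the Taylor Sign Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that classical solutions of the three-dimensional compressible Euler equations for a liquid with a free surface are not determined by their initial data, even when the Taylor sign condition holds. For every $\alpha<1$ we construct data in a horizontally periodic layer that give rise to a continuum of irrotational solutions of class $C^{1,\alpha}$. There is no external force, the Taylor coefficient stays close to one, and the free surfaces have any prescribed finite smoothness. One solution is planar, and each of the others departs from it at a single point of the initial surface. The exponent is sharp: a planar solution of class $C^{1,1}$ is unique among all $C^1$ solutions. The second solution is produced by an infinite cascade, in which sound amplifies a surface wave by parametric resonance and the momentum flux of that wave excites a much longer one.
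\end{abstract}

\section{Introduction}

\subsection{The free-boundary problem}

We consider a compressible liquid moving freely in three dimensions, without gravity or surface tension. As in \cite{LZ}, the pressure law is $P(\rho)=\rho$ and the boundary density is one. The enthalpy $h=\log\rho$ and the velocity $u$ solve
\begin{equation}\label{eq:CE}
D_th+\divg u=0,\qquad D_tu+\nabla h=0\qquad\text{in }\Omega_t,
\end{equation}
where $D_t=\partial_t+u\cdot\nabla$. The surface $\Gamma_t=\partial\Omega_t$ is carried by the flow, and
\begin{equation}\label{eq:BC}
h=0\qquad\text{on }\Gamma_t.
\end{equation}
The standard stability assumption is the Taylor sign condition
\begin{equation}\label{eq:TS}
a:=-\nabla h\cdot n_{\Gamma_t}\geq c>0\qquad\text{on }\Gamma_t.
\end{equation}

Luo and Zhang \cite{LZ} proved Hadamard well-posedness under \eqref{eq:TS} in a Sobolev class with $s>3$, and uniqueness for solutions of class $C^2$. Two derivatives are used because the growth of the linearized energy involves $D_ta$. Without a boundary, one bounded derivative suffices for uniqueness \cite{Da}. It is therefore natural to expect that \eqref{eq:TS} determines the evolution of every classical solution. We prove that it does not, and that the second derivative cannot be replaced by a H\"older condition of any order below one.

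\subsection{The main result}

We work with layers $\Omega_t=\{\eta^-(t,x')<x_3<\eta^+(t,x')\}$, $x'\in\mathbb T^2$. A solution is \emph{of class} $C^{1,\alpha}$ if $h,u,\eta^\pm$ are $C^{1,\alpha}$ in space and time up to the boundary, and similarly for $C^1$. It is \emph{planar} if it is independent of $x'$ and $u$ is vertical.

\begin{theorem}[Non-uniqueness]\label{thm:main}
Let $\alpha\in(0,1)$, $r\in\mathbb N$ and $\varepsilon\in(0,\frac12)$. There are $T>0$ and a planar solution $(\bar h,\bar u,\bar\Omega_t)$ of \eqref{eq:CE}--\eqref{eq:BC} on $[0,T]$, of class $C^{1,\alpha}$ and with Taylor coefficient satisfying $\|\bar a-1\|_{C^\alpha}\leq\varepsilon$, that has the following property. For every point $x_*$ of the upper surface of $\bar\Omega_0$ there is a solution $(h,u,\Omega_t)$ on $[0,T]$ with the same initial state such that:

(i) it is of class $C^{1,\alpha}$, $\curl u=0$, and $\eta^\pm(t,\cdot)$ are bounded in $C^r(\mathbb T^2)$;

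(ii) its Taylor coefficient is at least $1-2\varepsilon$;

(iii) at time $t$ it agrees with the planar solution outside the ball $B(x_*,3t)$, and the two differ along a sequence of times tending to zero.
\end{theorem}

Different points $x_*$ give different solutions. All of them are classical and conserve mass, momentum and energy, so no entropy condition distinguishes between them. The range of $\alpha$ is optimal.

\begin{theorem}[Uniqueness at the endpoint]\label{thm:uniq}
A planar solution of class $C^{1,1}$ satisfying \eqref{eq:TS} is the only solution of class $C^1$ with its initial state.
\end{theorem}

The layer is used so that exact plane sound waves are available. We do not treat bounded liquid bodies or other pressure laws.

\subsection{Related work}

Local existence for compressible liquids under \eqref{eq:TS} goes back to Lindblad \cite{Li}; see also \cite{Tr,CHS}. The closest earlier result is the distance estimate of \cite[Theorem~3.1]{LZ}, which gives uniqueness in $C^2$ for bounded bodies. For incompressible fluids, Ifrim, Pineau, Tataru and Taylor \cite{IPTT} proved uniqueness when $u$ and $D_tp$ are Lipschitz and the surface is $C^{1,1/2}$. There the pressure solves an elliptic equation, and their assumption on $D_tp$ follows from the regularity in Theorem~\ref{thm:main}(i) with $r\geq2$. The failure of uniqueness found here is thus due to compressibility. Ebin's ill-posedness theorem \cite{Eb} concerns flows violating \eqref{eq:TS}, and convex integration, as in \cite{CDK}, produces solutions that are not Lipschitz.

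Several ideas in the proof come from earlier work. The amplification is Faraday's instability, analysed by Benjamin and Ursell \cite{BU}. Our Taylor coefficient is the oscillating coefficient of Colombini, De Giorgi and Spagnolo \cite{CDS}. Non-uniqueness for linear hyperbolic equations with rough coefficients, where a lower-order term is designed to pass the solution from one frequency to the next, is due to Colombini, Jannelli and Spagnolo \cite{CJS}. Here no such term can be chosen, and the transfer has to come from the Euler nonlinearity. Inverse cascades have recently been used for non-uniqueness in incompressible flows with non-Lipschitz velocity \cite{CP,Ch,Co,HQSZ}, and the tuning of one remote amplitude appears for a shell model in \cite{CDP}. We also use Alinhac's good unknown \cite{Al}, a bootstrap in the manner of Guo and Strauss \cite{GS}, and moment identities related to those of Benjamin and Olver \cite{BO}.

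\subsection{Technical difficulties and main ideas}

\paragraph{Amplification.}
Incoming sound can produce any Taylor coefficient $a(t)$ near one on a flat surface. In the frame of that surface, let $\Theta=e^{|\xi|y+i\xi\cdot x'}$ and $I=\int\rho\,\Theta\,dx$. Since $\Theta$ is harmonic, the pressure drops out, and
\[
\ddot I+a(t)|\xi|I=\int\rho\,\nabla^2\Theta(u,u)\,dx.
\]
An oscillation of $a$ at frequency $2\sqrt{k_n}$ therefore amplifies waves with $|\xi|\approx k_n$. We place such oscillations on time intervals $I_n$ shrinking to $t=0$.

\paragraph{Transfer between frequencies.}
Amplification alone does not give non-uniqueness, because each Fourier mode solves a linear ODE. The wave of the next stage must be generated by the right-hand side. For collinear surface waves this source vanishes to leading order, which reflects the null structure of water waves \cite{Wu}. In three dimensions, its sum over two orthogonal directions is a positive multiple of the kinetic energy of a localized short wave. Localization comes from the finite speed of sound: stage $n+1$ ends at time $k_n^{-2}$, so its wave looks like a point source at the wavelength $k_n^{-1}$.

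\paragraph{Sound emitted by the short wave.}
The short wave also radiates sound, with an amplitude much larger than the source just described. To exclude a cancellation, we test the equations against an approximate solution of the adjoint problem that is accurate to arbitrarily high order.

\paragraph{Waves left over from earlier stages.}
The usual energy estimate allows the factor $\exp\int|\dot a|$ at all frequencies. This would be fatal, since infinitely many earlier waves remain on the surface. A virial correction removes the factor from the top-order energy.

\subsection{Outline of the proof}

Section~\ref{sec:prel} constructs the planar solution and proves Theorem~\ref{thm:uniq}. Section~\ref{sec:ap} gives the high-order estimate, and Section~\ref{sec:lin} studies the linearized equations one frequency at a time. Section~\ref{sec:test} builds the test fields. Section~\ref{sec:casc} carries out one step of the cascade and then proves Theorem~\ref{thm:main}.

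\section{Preliminaries}\label{sec:prel}

\subsection{Parameters and the Taylor coefficient}

We may assume $\alpha\geq\frac12$. Fix $B\geq100/(1-\alpha)$ and $m=r+10$. We then choose $M$ large, and finally $k_0$ large. \emph{Exponents denoted by $C$ depend on $B$ and $m$ only, and not on $M$.} Constants implied by $\lesssim$ and $O(\cdot)$ may also depend on $M$, but not on $k_0$ or on the indices $n,L$ below. The symbol $o(1)$ refers to $k_0\to\infty$. For $n\geq0$ put
\begin{gather*}
k_{n+1}=k_n^B,\qquad\omega_n=k_n^{1/2},\qquad t_n=k_n^{-2/B},\qquad I_n=[t_{n+1},t_n],\\
\epsilon_n=k_n^{-M},\qquad G_n=\frac{\epsilon_n}{\epsilon_{n+1}^2},\qquad\mu_n=\frac{\log G_n}{|I_n|},\qquad\delta_n=\frac{4\mu_n}{\omega_n}.
\end{gather*}
Thus $t_{n+1}=k_n^{-2}$, $\mu_nt_n\sim\log k_n$ and $t_n^{-1}\leq\mu_n\leq k_n^{3/B}$. The final time is $T=t_0$. When $n$ is fixed we omit it from $k,\omega,\mu,\delta,G$ and write $\hat t=t-t_{n+1}$.

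Let $\chi_n$ be a cutoff supported in the interior of $I_n$, equal to one at distance at least $1/\omega$ from the endpoints, with $|\chi_n^{(j)}|\lesssim\omega^j$. Set $a=1$ outside $(0,t_0)$, and on $I_n$ set
\[
a=1+\delta\chi_n\sin2\omega\hat t+\frac{2\mu\dot\chi_n}{\omega^2}\sin^2\omega\hat t-\frac{4\mu^2\chi_n^2}{\omega^2}\sin^4\omega\hat t.
\]
Let $a_L$ be the smooth function equal to $a$ for $t\geq t_{L+1}$ and to $1$ for $t\leq t_{L+1}$. Since $\delta_n\omega_n^\alpha=o(1)$, we have $\|a-1\|_{C^\alpha}=o(1)$. For $j\geq1$,
\begin{equation}\label{eq:abd}
|a^{(j)}|\lesssim\mu_n\omega_n^{j-1}\ \text{ on }[t_{n+1},\infty),\qquad|a^{(j)}(t)|\lesssim t^{-Bj},\qquad\int_0^Tt\,|\dot a|\,dt=o(1).
\end{equation}
The same statements hold for $a_L$. Differentiation shows that
\[
\ell=e^{-g}\sin\omega\hat t,\qquad g(t)=2\mu\int_0^t\chi_n\sin^2\omega\hat t\,dt,
\]
solves $\ddot\ell+a_nk\ell=0$ for $t\leq t_n$. We also claim that
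\begin{equation}\label{eq:ell}
\int_{I_n}\ell\sqrt a\,dt=\frac{1+o(1)}{\omega}.
\end{equation}
Indeed, where $\chi_n=1$ we have $g=g_0+\mu\hat t-\frac\delta8\sin2\omega\hat t$ with a constant $g_0=O(\delta)$. Hence
\[
\ell\sqrt a=e^{-g_0-\mu\hat t}\sin\omega\hat t\,\bigl(1+\tfrac58\delta\sin2\omega\hat t+O(\delta^2)\bigr).
\]
The second term oscillates and contributes $O(\delta/\omega)$. The third contributes $O(\delta^2/\mu)=O(\delta/\omega)$, and the error from the two end intervals is of the same size.

\subsection{The planar solution}

We use the frame $y=x_3-\bar\eta(t)$, where $\bar\eta''=a$, $\bar\eta(0)=1$ and $\bar\eta'(0)=0$. A planar flow with relative velocity $v$ and surface $y=0$ solves
\begin{equation}\label{eq:planar}
\bar D\bar h+v_y=0,\qquad\bar Dv+\bar h_y=-a,\qquad\bar h=v=0\text{ at }y=0,
\end{equation}
where $\bar D=\partial_t+v\partial_y$. In particular $\bar h_y=-a$ and $v_y=0$ at $y=0$. We write $\bar\rho=e^{\bar h}$. The retarded time $\tau$ is defined by $\bar D\tau=\tau_y$ and $\tau(t,0)=t$; it is constant along sound rays leaving the surface.

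\begin{lemma}\label{lem:planar}
There is $y_0>0$ such that \eqref{eq:planar}, with $a$ or any $a_L$, has a solution on $|t|,|y|\leq y_0$ that is uniformly bounded in $C^{1,\alpha}$, with $|v|\leq\frac14$ and $\frac12\leq\tau_y\leq2$. In $\{y\leq0,\ \tau\geq t_{n+1}\}$ it depends only on the values of $a$ on $[t_{n+1},\infty)$, and
\begin{equation}\label{eq:bg}
|\partial^{j+1}(\bar h,v)|\lesssim\mu_n\omega_n^{j-1},\qquad j\geq1.
\end{equation}
For $a_n$ this bound holds everywhere. Moreover, $|\partial^{j+1}(\bar h,v)|\lesssim\tau^{-Bj}$ where $\tau>0$ and $y\leq t/8$.
\end{lemma}
\proofheading{Proof}The Riemann invariants $r_\pm=v\pm\bar h+\int_0^ta$ satisfy
\[
\partial_yr_\pm+(v\pm1)^{-1}\partial_tr_\pm=0,\qquad r_\pm(t,0)=\int_0^ta.
\]
We solve this diagonal system by characteristics, with $y$ as the evolution variable and on both sides of $y=0$. This gives a $C^{1,\alpha}$ solution on a fixed square. Its value at a point depends only on $a$ between the feet of the two characteristics, and for $y\leq0$ the earlier foot is $\tau$. For $j\geq1$, the functions $\partial_t^{j+1}r_\pm$ satisfy linear equations along the characteristics. The coefficients are bounded, and the sources are products of lower derivatives and derivatives of $a$. Induction and \eqref{eq:abd} give the bounds, and the equation converts $y$-derivatives into $t$-derivatives. \proofqed

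To obtain a layer, reflect the solution in $x_3=0$, extend the data in $C^{1,\alpha}$ across the middle of $[-1,1]$, and solve the one-dimensional Cauchy problem there. By finite speed of propagation the three pieces agree on their overlaps for a time independent of $k_0$. This is the planar solution of Theorem~\ref{thm:main}. The rest of the construction takes place near $x_*$, which we take as the origin of $x=(x',y)$. We may thus let $x'$ range over $\mathbb R^2$.

\subsection{Perturbations and the distance estimate}

Consider a solution with enthalpy $\bar h+z$, relative velocity $ve_3+w$ and surface $y=\zeta(t,x')$. With $D_t=\bar D+w\cdot\nabla$ and $\mathbf n=(-\nabla'\zeta,1)$, the perturbation $S=(z,w,\zeta)$ satisfies
\begin{gather}
D_tz+\divg w=-\bar h_yw_3,\qquad D_tw+\nabla z=-v_yw_3e_3\qquad\text{in }y<\zeta,\label{eq:pert}\\
z=-\bar h,\qquad\partial_t\zeta=w\cdot\mathbf n+v\qquad\text{on }y=\zeta.\label{eq:pertbc}
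\end{gather}

\begin{lemma}\label{lem:dist}
Let $S$ be a $C^1$ solution with $\zeta$ small. Let $\varpi\geq0$ be a Lipschitz weight with trace $\varpi_\Gamma(t,x')$ on $y=\zeta$. Put $Q=-\int_0^\zeta\bar h\,dy\sim\zeta^2$ and
\[
D_\varpi=\frac12\int_{\Omega_t}\varpi(z^2+|w|^2)\,dx+\int\varpi_\Gamma Q\,dx'.
\]
With $A_0=1+\sup_{|y|\leq|\zeta|}|\partial_t\partial_y\bar h|$, we have
\[
\dot D_\varpi\leq O(D_\varpi)+\int_{\Omega_t}\Bigl(\tfrac12(z^2+|w|^2)D_t\varpi+zw\cdot\nabla\varpi\Bigr)dx+\int\bigl(Q\,\partial_t\varpi_\Gamma+O(A_0)\varpi_\Gamma\zeta^2\bigr)dx',
\]
where the constants depend on the $C^1$ norms of the two solutions.
\end{lemma}
\proofheading{Proof}Multiply \eqref{eq:pert} by $\varpi(z,w)$ and integrate. The boundary flux is $-\varpi_\Gamma z\,w\cdot\mathbf n$, and \eqref{eq:pertbc} gives
\[
-z\,w\cdot\mathbf n=\bar h(\partial_t\zeta-v)=-\partial_tQ-\int_0^\zeta\partial_t\bar h\,dy-\bar hv.
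\]
The last two terms are $O(A_0\zeta^2)$. \proofqed

\proofheading{Proof of Theorem~\ref{thm:uniq}}The Taylor coefficients of the planar solution are Lipschitz in time. Solving \eqref{eq:planar} as above therefore extends it across both surfaces with bounded second derivatives. Apply the computation of Lemma~\ref{lem:dist} with $\varpi=1$ and one boundary term for each surface. Since $A_0$ is bounded, Gr\"onwall's inequality shows that the set of times up to which the solutions agree is open. It is also closed. \proofqed

The second solution will be a limit of smooth ones. \emph{Until the last subsection we fix $L$ and write $a$ for $a_L$.} Let $\psi\geq0$ be a radial bump function, not identically zero, with $\psi\leq1$ and support in $|x|\leq\frac1{10}$. At the time $t_*=t_{L+1}$ we prescribe
\begin{equation}\label{eq:seed}
z=\lambda\,\psi\Bigl(\frac{x}{t_*}+\frac{e_3}4\Bigr),\qquad w=0,\qquad\zeta=0,
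\end{equation}
with a parameter $\lambda>0$. These data vanish near the surface, so they are compatible to all orders.

We use two known results. By \cite[Theorem~1.1]{Li}, smooth data on a domain diffeomorphic to a ball, satisfying \eqref{eq:TS} and the compatibility conditions of all orders, have a smooth solution for a short time. By \cite[Theorem~3.1]{LZ}, two $C^2$ solutions in a bounded body that satisfy \eqref{eq:TS} and have the same data coincide.

\begin{lemma}\label{lem:local}
The data \eqref{eq:seed} have a smooth solution $S$, which can be continued as long as it is small in $C^1$ and all its derivatives stay bounded. It is supported in $\{|x|\leq2t,\ \tau\geq t_*/4\}$ and is unique among $C^2$ solutions with this support. Moreover $\curl w=0$, the functions $z,w_3,\zeta$ are even in $x'$, and $w'=(w_1,w_2)$ is odd.
\end{lemma}
\proofheading{Proof}Suppose we have a smooth compatible state with this support at a time $t_1$. Extend its restriction to $|x|\leq\frac34y_0$ to a smooth body diffeomorphic to a ball, keeping \eqref{eq:BC} and \eqref{eq:TS}. For $j\geq1$, the $j$th compatibility condition expresses $\partial_n^jh$ ($j$ even) or $\partial_n^j(u\cdot n)$ ($j$ odd) through lower normal derivatives. Borel's lemma therefore restores all these conditions by a correction that vanishes where they already hold. Now apply \cite{Li}.

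In Lemma~\ref{lem:dist} take $\varpi=\min\{|x|-2t,\ \frac34y_0-|x|-2(t-t_1)\}_+$. The terms containing derivatives of $\varpi$ are nonpositive. So for a short time the solution is planar in $2t\leq|x|\leq y_0/2$, and it can be glued to the planar solution. The region $\tau<t_*/4$ does not meet the surface, and $S=0$ there by the usual finite speed of propagation. Any $C^2$ solution with the stated support can be glued into the same body, so uniqueness follows from \cite{LZ}. It implies the symmetry. Irrotationality is preserved by \eqref{eq:CE}. \proofqed

\section{A priori estimates}\label{sec:ap}

We flatten the surface by the map $(x',y)\mapsto(x',y+\varphi)$, where $\varphi=\chi(4y/t)\zeta$ and $\chi$ is a cutoff supported in $[-1,1]$ and equal to one near $0$. We keep the names $z,w$ for the resulting functions on $y<0$. They are supported in $|x|\leq3t$, and $\tau\geq t/2$ on the support of $\varphi$. Put $s=z|_{y=0}/a$, so that $|s|\sim|\zeta|$. With $K=4B$, define
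\begin{gather*}
\|S\|^2=\int_{y<0}\bar\rho\,(z^2+|w|^2)\,dx+a\int s^2\,dx',\\
N=\sum_{|\gamma|\leq m}\Bigl(\|\tau^{-K(m-|\gamma|)}\partial^\gamma(z,w)\|_{L^2}+t^{-K(m-|\gamma|)}\|\partial^\gamma\zeta\|_{L^2}\Bigr).
\end{gather*}
Here $\partial$ includes the time derivative.

\begin{proposition}\label{prop:ap}
There is $C_1=C_1(B,m)$ with the following property. As long as $t\leq T$ and $\|S(t)\|\leq t^{3C_1}$, the solution of Lemma~\ref{lem:local} exists and
\begin{equation}\label{eq:ap}
N(t)\leq\sup_{t_*\leq t'\leq t}(t')^{-C_1}\|S(t')\|.
\end{equation}
\end{proposition}
\proofheading{Proof}Since \eqref{eq:ap} gives $N\leq t^{2C_1}$, we may assume $N\leq t^{C_1}$ as a bootstrap hypothesis. In this proof $\nabla$ and $D_t$ keep their Eulerian meaning, while $\mathcal T=(\partial_t,\partial_1,\partial_2)$ acts in the flattened variables.

\textit{Step 1: quadratic terms.} Sobolev's inequality on balls of radius $\tau^K$ gives $|\partial^\gamma(z,w)|\lesssim\tau^{K(m-|\gamma|-2)}N$ for $|\gamma|\leq m-2$, and similarly for $\zeta$. We differentiate the equations at most $m$ times. A resulting term is called \emph{quadratic} if it is at least quadratic in $S$ and each factor has order at most $m$. On the boundary we also require that derivatives of $(z,w)$ have order at most $m-1$. Unbounded coefficients in these terms are bounded by powers of $1/t$ and occur only where $|y|\leq t/4$. For large $C_1$, quadratic terms are therefore $O(t^KN)$ in $L^2$, also with the weights appearing in $N$.

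\textit{Step 2: coercivity.} Since $v(t,\zeta)$ is quadratic, \eqref{eq:pertbc} says that $\partial_t\zeta-w_3$ is quadratic. The trace inequality $\|f\|_{L^2(y=0)}^2\lesssim\|f\|\,\|\partial_yf\|$ then gives
\begin{equation}\label{eq:ztime}
t^{-K(m-|\gamma|)}\|\partial^\gamma\zeta\|_{L^2}\lesssim t^{2B}N\qquad\text{if $\partial^\gamma$ contains $\partial_t$ and $|\gamma|\leq m$.}
\end{equation}
By \eqref{eq:pert} we can replace time derivatives of $(z,w)$ by spatial ones. As $|v|\leq\frac14$ and $\curl w=0$, we can also replace $\partial_y$ by $\mathcal T$. A derivative falling on the planar solution costs at most $\tau^{-B}$ and gains $\tau^K$, so these replacements produce errors $O(t^BN)$. Intermediate spatial derivatives are controlled by interpolation on balls of radius $\tau^K$. Thus
\begin{equation}\label{eq:coer}
N\lesssim\sum_{|\gamma|=m}\|\mathcal T^\gamma(z,w,\zeta)\|_{L^2}+N_0,\qquad N_0=\|\tau^{-Km}(z,w)\|_{L^2}+t^{-Km}\|\zeta\|_{L^2}.
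\end{equation}

To estimate $N_0$, use Lemma~\ref{lem:dist} with $\varpi=\tau^{-2Km}$. As $\bar D\tau=\tau_y$, the interior integrand is
\[
\varpi'(\tau)\,\tau_y\Bigl(\tfrac12(1+w_3)(z^2+|w|^2)+zw_3\Bigr).
\]
Since $\varpi'<0$ and $|w|\leq\tau$, it is at most $O(\varpi(z^2+|w|^2))$. The boundary integral is at most $t^{-C}\|\zeta\|_{L^2}^2$. Hence
\begin{equation}\label{eq:N0}
N_0(t)\lesssim\sup_{t'\leq t}(t')^{-C}\|S(t')\|.
\end{equation}

\textit{Step 3: the top-order energy.} For $|\gamma|=m$, define the good unknowns
\[
H=\mathcal T^\gamma z-\mathcal T^\gamma\varphi\,\nabla_3z,\qquad U=\mathcal T^\gamma w-\mathcal T^\gamma\varphi\,\nabla_3w.
\]
Up to quadratic terms, $\mathcal T^\gamma\nabla z=\nabla H$, and similarly for $w$ and for $\partial_t$. Also $\|\partial^{j+1}(\bar h,v)\,\partial^{m-j}(z,w)\|_{L^2}\lesssim N$ for $0\leq j\leq m$ by Lemma~\ref{lem:planar}. Therefore
\[
D_tH+\divg U=O_{L^2}(N),\qquad D_tU+\nabla H=O_{L^2}(N).
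\]
On the surface let $a_*=-\nabla_3(\bar h+z)$, so that $a_*=a+O(t^K)$ and $D_ta_*=\dot a+O(1)$. Differentiating \eqref{eq:pertbc} gives
\[
H=a_*\mathcal T^\gamma\zeta+r_\gamma,\qquad D_t\mathcal T^\gamma\zeta=U\cdot\mathbf n+O_{L^2}(N).
\]
The remainder $r_\gamma$ contains at most $m-1$ derivatives of $\zeta$. Its linear part is a combination of the terms $a^{(j)}\mathcal T^{m-j}\zeta$, $j\geq1$. By \eqref{eq:abd}, $\|r_\gamma\|_{L^2}\lesssim t^{3B}N$. Also $\|D_tr_\gamma\|_{L^2}\lesssim N$, because the only top-order linear term is $\dot a\,\partial_t\mathcal T^{m-1}\zeta$, to which \eqref{eq:ztime} applies. So $b=H/a_*$ satisfies $b=\mathcal T^\gamma\zeta+O_{L^2}(t^{3B}N)$ and $D_tb=U\cdot\mathbf n+O_{L^2}(N)$. It follows that
\begin{equation}\label{eq:Egam}
E_\gamma=\int_{\Omega_t}(H^2+|U|^2)\,dx+\int a_*b^2\,dx'\qquad\text{satisfies}\qquad\dot E_\gamma=\dot a\|b\|_{L^2}^2+O(N^2).
\end{equation}
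Let $E^t$ be the sum of the $E_\gamma$ for which $\mathcal T^\gamma$ contains $\partial_t$. By \eqref{eq:ztime},
\begin{equation}\label{eq:Et}
|\dot E^t|\lesssim N^2.
\end{equation}

\textit{Step 4: the virial correction.} Now let $\mathcal T^\gamma=\mathcal T^{\gamma'}\partial_i$ be purely horizontal, so that it commutes with the planar solution. Put
\[
\Psi=\mathcal T^{\gamma'}w_i+\partial_i\varphi\,\mathcal T^{\gamma'}w_3,\qquad V=\int_{\Omega_t}H\Psi\,dx+\int b\Psi\,dx'.
\]
The $L^2$ norms of $\Psi$ in the interior and on the surface are $O(t^{2B}N)$. Since $\curl w=0$, the difference $\nabla\Psi-U$ is quadratic. So is $D_t\Psi+H$, both in the interior and on the surface. Indeed, $\nabla_iz+\partial_i\varphi\,\nabla_3z=\partial_iz$, so the remaining terms carry at most $m-1$ derivatives of $(z,w)$. In $\dot V$ the two boundary terms containing $U\cdot\mathbf n$ cancel, and
\[
|V|\lesssim t^{2B}N^2,\qquad\dot V=\|U\|_{L^2}^2-\|H\|_{L^2}^2-a\|b\|_{L^2}^2+O(t^{2B}N^2).
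\]
Let $\tilde E_\gamma=a^{-1/2}E_\gamma+\frac12a^{-3/2}\dot aV$. By \eqref{eq:Egam} and \eqref{eq:abd},
\[
\frac d{dt}\tilde E_\gamma=-a^{-3/2}\dot a\,\|H\|_{L^2}^2+O(N^2).
\]
Up to quadratic terms, $H=-\mathcal T^{\gamma'}(\partial_tw_i+v\partial_yw_i)$, and $|v|\lesssim t$ on the support. Hence $\|H\|_{L^2}^2\lesssim E^t+t^2N^2$.

\textit{Step 5: conclusion.} Let $\bar N=\sup_{[t_*,t]}N$. By \eqref{eq:Et}, $E^t(t')\lesssim N(t_*)^2+t'\bar N^2$ for $t'\leq t$. The last bound in \eqref{eq:abd} then gives
\[
E^t+\sum\tilde E_\gamma\lesssim t_*^{-B}N(t_*)^2+o(1)\bar N^2.
\]
For the data \eqref{eq:seed} we have $N(t_*)\leq t_*^{-C}\|S(t_*)\|$. Combining this with \eqref{eq:coer} and \eqref{eq:N0} proves \eqref{eq:ap}.

It remains to continue the solution. Repeat Steps 2 and 3 at orders $m'>m$, with constants that may depend on $t_*$. All factors but one in a quadratic term are bounded by the estimate of order $m'-1$, and the terms absorbed in Step 2 only require smallness in $C^1$. So the inequality for the energy of order $m'$ is linear. All derivatives stay bounded, and Lemma~\ref{lem:local} applies. \proofqed

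\section{The linearized equations}\label{sec:lin}

In the flattened variables, and now with the flat gradient, we have
\begin{equation}\label{eq:lin}
\begin{gathered}
\bar Dz+\divg w+\bar h_yw_3=f_1,\qquad\bar Dw+\nabla z+v_yw_3e_3=f_2\qquad\text{in }y<0,\\
z=as,\qquad\dot s=w_3+f_3\qquad\text{on }y=0,
\end{gathered}
\end{equation}
where $\|f\|_{L^2}\leq t^{-C}N^2$. Take the unitary Fourier transform in $x'$ and fix $\xi$, with $\kappa=|\xi|>0$. In this section $z,w,s,f$ denote the transforms. Let $\phi=\|(f_1,f_2)\|_{L^2_y}+|f_3|$ and define
\begin{gather*}
e=\int\bar\rho\,(|z|^2+|w|^2)\,dy+as^2,\\
p=s+\int\bar\rho\,z\,e^{\kappa y}dy,\qquad q=\kappa^{-1/2}\int\bar\rho\,(\kappa w_3-i\xi\cdot w')e^{\kappa y}dy,\qquad Z=a^{1/4}p-ia^{-1/4}q.
\end{gather*}
By the symmetry in Lemma~\ref{lem:local}, $s,p,q$ are real. The harmonic part of the velocity and the energy of the remainder are
\begin{equation}\label{eq:flat}
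w^\flat=\kappa^{-1/2}q\,(i\xi,\kappa)\,e^{\kappa y},\qquad R=\int\bar\rho\,(|z|^2+|w-w^\flat|^2)\,dy,
\end{equation}
with $\bar\rho$ continued by a constant below $-y_0$. Note that $\int|w^\flat|^2dy=q^2$. Fix $n\leq L$ and put
\[
\Delta=\sqrt\kappa-\omega,\qquad\beta=(\mu^2-\Delta^2)_+^{1/2},\qquad\mathcal B_n=\{\xi:|\Delta|\leq\mu/2\},\qquad\sigma(t)=\int_{t_{n+1}}^t\sqrt a\,dt.
\]

\begin{lemma}\label{lem:mode}
For $t\in I_n$ the following estimates hold.

(i) For every $\xi$,
\[
e(t)^{1/2}\lesssim\log^2k\,\Bigl(e^{\beta\hat t}e(t_{n+1})^{1/2}+\int_{t_{n+1}}^te^{\beta(t-t')}\phi\,dt'\Bigr).
\]

(ii) If $\xi\in\mathcal B_n$ and $F=e(t_{n+1})^{1/2}+\int_{I_n}\phi$, then
\[
e(t)\lesssim e(t_n)+kF^2,\qquad R(t_n)\lesssim k^{-1/2}e(t_n)+kF^2.
\]

(iii) If $\xi\in\mathcal B_{n+1}$, then
\[
|Z(t)-e^{i\sqrt\kappa\sigma(t)}Z(t_{n+1})|+R(t)^{1/2}\lesssim R(t_{n+1})^{1/2}+k^{-1}e(t_{n+1})^{1/2}+k^2\int_{t_{n+1}}^t\phi\,dt'.
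\]
\end{lemma}
\proofheading{Proof}\textit{Step 1: energy and moments.} Integration by parts in \eqref{eq:lin} gives
\begin{equation}\label{eq:edot}
\dot e=\dot as^2-2\int\bar\rho\,v_y|w_3|^2dy+O(\phi e^{1/2})
\end{equation}
and
\begin{align*}
\dot p&=\sqrt\kappa\,q+\kappa\int\bar\rho\,vz\,e^{\kappa y}dy+O(\phi),\\
\dot q&=-a\sqrt\kappa\,p+\sqrt\kappa\int\bar\rho\,\bigl((\bar h_y+a)z-v_yw_3+v(\kappa w_3-i\xi\cdot w')\bigr)e^{\kappa y}dy+O(\phi).
\end{align*}
We have $|\bar h_y+a|+|v_y|\lesssim|y|^{1/2}$ and $|v|\lesssim|y|^{3/2}$. So both integral terms are $O(\langle\kappa\rangle^{-1/2}e^{1/2})$, and
\begin{equation}\label{eq:Z}
\dot Z=i\sqrt{a\kappa}\,Z+\frac{\dot a}{4a}\bar Z+O\bigl(\langle\kappa\rangle^{-1/2}e^{1/2}+\phi\bigr).
\end{equation}
Since $z$ is supported in $y\geq-3t$, we also have $|s-p|^2\lesssim\min\{t,\kappa^{-1}\}\,e$.

For $\kappa\geq1$, the quantity $e_1=e-ap^2-q^2=e-\sqrt a|Z|^2$ satisfies
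\begin{equation}\label{eq:rest}
e_1=R+O(\kappa^{-1/2}e),\qquad|\dot e_1|\lesssim|e_1|+\mu\kappa^{-1/2}e+\phi e^{1/2}.
\end{equation}
The first relation follows from $\bar\rho=1+O(|y|)$ and the bound for $s-p$. For the second, subtract the derivative of $ap^2+q^2$ from \eqref{eq:edot}, and use $\int|v_y||w_3|^2dy\lesssim R+\kappa^{-1/2}e$.

\textit{Step 2: averaging.} Let $Y=e^{-i\sqrt\kappa\sigma}Z$. Apart from the error in \eqref{eq:Z}, it solves $\dot Y=\frac{\dot a}{4a}e^{-2i\sqrt\kappa\sigma}\bar Y$. On $I_n$ we have $\frac{\dot a}{4a}=\mu(e^{2i\omega\hat t}+e^{-2i\omega\hat t})$ up to a function of $L^1$ norm $O(\delta\log k)$. Put $\mu_*=\mu$ if $|\Delta|\leq\omega/4$, and $\mu_*=0$ otherwise. Then
\[
\mathcal G(t)=\int_{t_{n+1}}^t\Bigl(\frac{\dot a}{4a}e^{-2i\sqrt\kappa\sigma}-\mu_*e^{-2i\Delta\hat t}\Bigr)dt=O(\delta\log^2k).
\]
To see this, integrate by parts in the terms whose phase has derivative $\gtrsim\omega+\sqrt\kappa$. If $|\Delta|\leq\omega/4$ one term remains, and there we use $\sqrt\kappa(\sigma-\hat t)=O(\delta\log k)$. The variable $W=e^{i\Delta\hat t}(Y-\mathcal G\bar Y)$ satisfies $|W|\sim|Z|$. Since $\mu\delta\log^2k\leq1$,
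\begin{equation}\label{eq:W}
\dot W=i\Delta W+\mu_*\bar W+O(e^{1/2}+\phi).
\end{equation}
The real-linear map $W\mapsto i\Delta W+\mu_*\bar W$ has square $\mu_*^2-\Delta^2$. Its exponential therefore has norm $O((1+\mu|t|)e^{\beta|t|})$.

\textit{Step 3: proof of (i).} Let $\bar e$ and $W_*$ be the suprema of $e^{-\beta\hat t}e^{1/2}$ and $e^{-\beta\hat t}|W|$ up to time $t$. Let $F_\beta=e(t_{n+1})^{1/2}+\int_{t_{n+1}}^te^{-\beta\hat t}\phi$. From \eqref{eq:W}, \eqref{eq:edot} and $s^2\lesssim|W|^2+te$ we get
\[
W_*\lesssim\log k\,(F_\beta+t_n\bar e),\qquad\bar e^2\lesssim F_\beta^2+F_\beta\bar e+\log k\,(W_*^2+t_n\bar e^2).
\]
As $t_n\log^3k=o(1)$, this proves (i).

\textit{Step 4: proof of (ii).} For $|\Delta|\leq\mu/2$, \eqref{eq:W} gives
\[
\frac d{dt}\operatorname{Re}W^2\geq\mu|W|^2-O(e+\phi e^{1/2}).
\]
Put $\mathcal I=\mu\int_{I_n}e$ and $e_*=\sup_{I_n}e$. By \eqref{eq:edot}, $e_*\lesssim\mathcal I+F^2$. Integrating the last inequality and \eqref{eq:rest},
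\[
\mu\int_{I_n}|W|^2\lesssim e(t_n)+F^2+Fe_*^{1/2}+\mu^{-1}\mathcal I,\qquad\sup_{I_n}|e_1|\lesssim F^2+Fe_*^{1/2}+k^{-1/2}\mathcal I.
\]
Since $e\lesssim|W|^2+|e_1|$ and $\mu t_n\lesssim\log k$, we obtain $\mathcal I+e_*\lesssim e(t_n)+F^2\log^2k$. The bound for $R$ follows from the bound for $e_1$ and Young's inequality.

\textit{Step 5: proof of (iii).} Here $\kappa\sim k^B$ and $\beta=0$. One integration by parts gives the better bound $|\mathcal G|\lesssim\mu\omega\kappa^{-1/2}$. Hence
\[
\Bigl|\frac d{dt}(Y-\mathcal G\bar Y)\Bigr|\lesssim\mu^2\omega\kappa^{-1/2}e^{1/2}+\phi.
\]
Integrate this inequality and \eqref{eq:rest}, and bound $e$ by (i). \proofqed

\section{Test fields for the adjoint problem}\label{sec:test}

Fix $n\leq L$ and set
\[
\mathsf c=\cos kx_1+\cos kx_2,\qquad\Theta=e^{ky}\mathsf c,\qquad\mathsf w(t)=e^{-\mu\max\{\hat t,0\}}.
\]
Thus $\mathsf w(t_n)=G^{-1}$ and $|\ell^{(j)}|\lesssim\omega^j\mathsf w$. For a function $\vartheta$ and a vector field $\Xi$, define
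\[
\mathcal R_1=\bar D\Xi-v_y\Xi_3e_3+\nabla\vartheta,\qquad\mathcal R_2=\bar D\vartheta+\divg\Xi+\bar h_y\Xi_3.
\]

\begin{lemma}\label{lem:test}
For every $J$ there are smooth $\vartheta,\Xi$ on $\{y\leq0,\ \tau\geq0,\ t_{n+2}\leq t\leq t_n\}$ with the following properties. The implicit constants may depend on $J$.

(i) $|\vartheta|+|\Xi|\lesssim\mathsf w$, $|\mathcal R_1|\lesssim k^{-J}$, $\mathcal R_2=0$, and $\nabla\Xi=\ell k^{-1}\nabla^2\Theta+O(\omega\mathsf w)$.

(ii) On $y=0$ we have $\divg\Xi=0$ and
\[
|\partial_y\divg\Xi|\lesssim\omega\mathsf w+\mathbf1_{t\leq t_{n+1}}\,\mu_{n+1}(1+\omega t_n).
\]

(iii) In $|y|\leq t/4$, the derivatives of order at most five are $O(k^C\mathsf w)$.

(iv) If $n=L$, then $\vartheta=-\omega^{-1}\Theta+O(k^{-1})$ at $t=t_{n+1}$.
\end{lemma}
\proofheading{Proof}Use the mass coordinate $\nu=\int_0^y\bar\rho\,dy$, in which $\bar D=\partial_t$ and $\partial_y=\bar\rho\,\partial_\nu$. We look for
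\[
\vartheta=\theta\,\mathsf c,\qquad\Xi=\bigl(Y\nabla'\mathsf c,\ X\mathsf c/\bar\rho\bigr),
\]
where $\theta,X,Y$ are functions of $(t,\nu)$ satisfying
\begin{equation}\label{eq:adj}
X_t+\bar\rho^2\theta_\nu=0,\qquad\theta_t+X_\nu=k^2Y,\qquad\theta_t=aX\ \text{ at }\nu=0.
\end{equation}
Then $\mathcal R_2=0$ and $\mathcal R_1=((Y_t+\theta)\nabla'\mathsf c,0)$, where
\[
k^2(Y_t+\theta)=\mathcal L\theta:=\theta_{tt}-(\bar\rho^2\theta_\nu)_\nu+k^2\theta.
\]
Moreover $\divg\Xi=-(\theta_t+\bar h_\nu X)\mathsf c$, which vanishes at $\nu=0$. Equation \eqref{eq:planar} gives $\bar\rho_{\nu\nu}=-(1/\bar\rho)_{tt}$, and this is zero at $\nu=0$. Hence
\begin{equation}\label{eq:ddiv}
\partial_y\divg\Xi=(-\theta_{t\nu}+aX_\nu+a^2X)\,\mathsf c\qquad\text{at }\nu=0.
\end{equation}

\textit{Step 1: the planar flow of $a_n$.} We first solve the problem with $a_n$ and its density $\bar\rho_*$ in place of $a$ and $\bar\rho$. We cut off $\bar\rho_*^2-1$ at a fixed depth, so that it is defined for all $\nu\leq0$. Write $f\in\mathcal S(A)$ if
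\[
|\partial_t^i\partial_\nu^jf|\lesssim_{i,j,c}A\,\omega^ik^je^{ck\nu}\mathsf w(t)\qquad\text{for all }i,j\geq0,\ c<1,\ 0\leq t\leq t_n.
\]
We have $\mathcal L_*=-(\partial_\nu^2-k^2)+\mathcal P$, where $\mathcal P\theta=\theta_{tt}-((\bar\rho_*^2-1)\theta_\nu)_\nu$. By \eqref{eq:bg} and $\bar\rho_*|_{\nu=0}=1$, the operator $\mathcal P$ maps $\mathcal S(A)$ to $\mathcal S(kA)$. The boundary condition for $\theta$ is $(\theta_t/a_n)_t+\theta_\nu=0$. It holds for $\theta_0=-k^{-1}\dot\ell\,e^{k\nu}\in\mathcal S(\omega^{-1})$.

Given $\theta_j\in\mathcal S(A)$, define $\theta_{j+1}=\theta_{j+1}^0+c_{j+1}(t)e^{k\nu}$ by
\[
(\partial_\nu^2-k^2)\theta^0_{j+1}=\mathcal P\theta_j,\quad\theta^0_{j+1}|_{\nu=0}=0,\qquad\frac d{dt}\Bigl(\frac{\dot c_{j+1}}{a_n}\Bigr)+kc_{j+1}=-\partial_\nu\theta^0_{j+1}|_{\nu=0},
\]
with $c_{j+1}=\dot c_{j+1}=0$ at $t_n$. The Green function on the half-line gives $\theta_{j+1}^0\in\mathcal S(A/k)$. In the variables $(\dot c/a_n,-\omega c)$, the ODE is the system for $(p,q)$ with $\Delta=0$. By Step 2 of Lemma~\ref{lem:mode}, its propagator from $t'$ back to $t$ has norm $O(\log k\cdot\mathsf w(t)/\mathsf w(t'))$. Since $t_n\log k\leq1$, we get $\theta_{j+1}\in\mathcal S(A/\omega)$.

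Let $\theta^*=\sum_{j\leq2J}\theta_j$. It satisfies the boundary condition, and $\mathcal L_*\theta^*=\mathcal P\theta_{2J}\in\mathcal S(k^{1-J})$. Also $\theta^*-e^{k\nu}\theta^*|_{\nu=0}\in\mathcal S(\omega^{-3})$. Put $\ell^*=\theta^*_t|_{\nu=0}/a_n$. Define $X^*$ by $X^*_t=-\bar\rho_*^2\theta^*_\nu$ and $X^*=\ell^*e^{k\nu}$ at $t_n$, and define $Y^*$ by the second equation in \eqref{eq:adj}. Since $\dot\ell^*=-\theta^*_\nu|_{\nu=0}$, the function $(X^*-\ell^*e^{k\nu})_t$ lies in $\mathcal S(\omega^{-1})$ and vanishes at $\nu=0$. So \eqref{eq:adj} holds for the flow of $a_n$. As $\theta^*-\theta_0\in\mathcal S(\omega^{-2})$, we conclude that
\begin{equation}\label{eq:XY}
X^*-\ell e^{k\nu},\quad kY^*-\ell e^{k\nu}\ \in\ \mathcal S(\omega^{-1}).
\end{equation}
In particular, at $\nu=0$,
\begin{equation}\label{eq:starbd}
-\theta^*_{t\nu}+a_nX^*_\nu=X^*_{tt}+a_nX^*_\nu=\ddot\ell+a_nk\ell+O(\omega\mathsf w)=O(\omega\mathsf w).
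\end{equation}

\textit{Step 2: the sound from earlier stages.} As a function of $(t,\nu)$, the difference $d=\bar\rho^2-\bar\rho_*^2$ vanishes for $\tau\geq t_{n+1}$. Both densities are bounded in $C^{1,1/2}$, and $t_{n+1}=k^{-2}$. So in the strip $0\leq\tau\leq t_{n+1}$,
\[
|d|\lesssim k^{-3},\qquad|\partial d|+|a-a_n|\lesssim k^{-1}.
\]
By \eqref{eq:bg}, also $|\partial^2d|\lesssim\mu_{n+1}$ for $\tau\geq t_{n+2}$. We solve backward, from zero data at $t_n$, the linear problem
\begin{gather*}
X^\sharp_t+\bar\rho^2\theta^\sharp_\nu=-d\,\theta^*_\nu,\qquad\theta^\sharp_t+X^\sharp_\nu=k^2Y^\sharp,\qquad Y^\sharp_t+\theta^\sharp=0,\\
\theta^\sharp_t=aX^\sharp+(a-a_n)X^*\quad\text{at }\nu=0.
\end{gather*}
The sources vanish near the corner $(t_n,0)$, so the solution is smooth. It vanishes for $\tau\geq t_{n+1}$, and identically if $n=L$. The sum $(\theta,X,Y)$ of the two solutions satisfies \eqref{eq:adj}, and $k^2(Y_t+\theta)=\mathcal L_*\theta^*$. Moreover,
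\[
\mathcal L\theta^\sharp=F^\sharp:=(d\,\theta^*_\nu)_\nu=O(\mathsf w).
\]

Let $Q_1=\sup|\partial\theta^\sharp|/\mathsf w$. A line $\nu=\text{const}$ crosses the strip in time $O(k^{-2})$. Integrating forward along it, and noting that $\mathsf w$ is nonincreasing, we get
\[
|\theta^\sharp|+|X^\sharp|+|Y^\sharp_\nu|+k^2|Y^\sharp|\lesssim k^{-2}(1+Q_1)\mathsf w.
\]
The functions $\theta_\pm=(\partial_t\pm\bar\rho\,\partial_\nu)\theta^\sharp$ therefore satisfy
\[
(\partial_t\mp\bar\rho\,\partial_\nu)\theta_\pm=O\bigl((1+Q_1)\mathsf w\bigr),\qquad(\theta_++\theta_-)|_{\nu=0}=O\bigl((1+k^{-2}Q_1)\mathsf w\bigr).
\]
Followed forward in time, a characteristic reaches the zero data after at most one reflection and within time $t_n$. Hence $Q_1\lesssim1+(t_n+k^{-2})Q_1$, and so $Q_1\lesssim1$. Then also $X^\sharp_\nu=O(\mathsf w)$, and the correction contributes $O(\mathsf w)$ to $\nabla\Xi$. With \eqref{eq:XY} and $e^{k\nu}-e^{ky}=O(k^{-1})$, this proves (i) and (iv).

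Next let $Q_2$ be the supremum of $|\partial^2\theta^\sharp|$ over $\tau\geq t_{n+2}$. Forward characteristics stay in this region. Using $k^2\leq\mu_{n+1}$, we find there that
\[
\mathcal L\theta^\sharp_t=F^\sharp_t+\bigl((\bar\rho^2)_t\theta^\sharp_\nu\bigr)_\nu=O(\mu_{n+1}\omega+Q_2),\qquad k^2\theta^\sharp_t=O(\mu_{n+1}).
\]
At $\nu=0$ we have $\theta^\sharp_{tt}=O(\mu_{n+1})$, and at $t=t_n$ we have $\theta^\sharp_{tt}=F^\sharp$ and $\theta^\sharp_{t\nu}=0$. Apply the same argument to $\theta^\sharp_t$, and recover $\theta^\sharp_{\nu\nu}$ from the equation. The result is $Q_2\lesssim\mu_{n+1}(1+\omega t_n)$. With \eqref{eq:ddiv} and \eqref{eq:starbd} this proves (ii).

Finally, in $\tau\geq t_{n+2}/2$ the derivatives of $\bar\rho$ and $a$ of any fixed order are $O(k^C)$. Repeating the argument for higher time derivatives, with the weight $\mathsf w$, gives (iii). \proofqed

Extend $\vartheta,\Xi$ to $y>0$ by their Taylor polynomials of degree three in $y$. With $\rho=e^{\bar h+z}$, define in the unflattened variables
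\[
\mathcal M(t)=\int_{\Omega_t}\rho\,w\cdot\Xi\,dx+\int\vartheta\,(\rho\mathbf1_{y<\zeta}-\bar\rho\mathbf1_{y<0})\,dx.
\]

\begin{lemma}\label{lem:M}
Under the assumptions of Proposition~\ref{prop:ap}, $|\mathcal M|\lesssim\mathsf w\|S\|$, and
\begin{multline}\label{eq:M}
\dot{\mathcal M}=\frac\ell k\int_{y<0}\nabla^2\Theta(w,w)\,dx+O\Bigl(\bigl(\omega\mathsf w+\mathbf1_{t\leq t_{n+1}}\mu_{n+1}(1+\omega t_n)\bigr)\|S\|^2\Bigr)\\
+O\bigl(k^C\mathsf wN^3+k^{-J}\|S\|\bigr),
\end{multline}
where $w$ is taken in the flattened variables.
\end{lemma}
\proofheading{Proof}The first bound holds because $S$ has compact support; on the layer $0<y<\zeta$ we use Lemma~\ref{lem:test}(iii) and $k^C|\zeta|\leq1$. Since $\rho\nabla z=\nabla\rho-\rho\bar h_ye_3$, \eqref{eq:pert} gives
\[
\rho D_t(w\cdot\Xi+\vartheta)=\rho\bigl(\nabla\Xi(w,w)+w\cdot\mathcal R_1+\mathcal R_2\bigr)-\divg\Xi-\divg\bigl((\rho-1)\Xi\bigr).
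\]
Subtract the same identity for the planar solution and integrate. The last divergence contributes nothing, since both densities equal one on their surfaces. We obtain
\[
\dot{\mathcal M}=\int_{\Omega_t}\rho\bigl(\nabla\Xi(w,w)+w\cdot\mathcal R_1\bigr)dx+\int\mathcal R_2(\rho\mathbf1_{y<\zeta}-\bar\rho\mathbf1_{y<0})\,dx-\int\!\!\int_0^\zeta\divg\Xi\,dy\,dx'.
\]
For $y>0$ we have $\mathcal R_1=O(k^{-J}+k^C\mathsf wy)$ and $\mathcal R_2=O(k^C\mathsf wy^2)$. Also $\int_0^\zeta\divg\Xi\,dy=\frac12\zeta^2\partial_y\divg\Xi|_{y=0}+O(k^C\mathsf w|\zeta|^3)$. Flattening produces only cubic errors, and $(\bar\rho-1)k^{-1}\nabla^2\Theta=O(1)$. Now \eqref{eq:M} follows from Lemma~\ref{lem:test}. \proofqed

\section{Construction of the second solution}\label{sec:casc}

\subsection{One step of the cascade}

Let $\Pi_{\mathcal E}$ denote the Fourier projection in $x'$ onto a set $\mathcal E$. We will keep the amplitude at time $t_n$ in the window
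\[
\mathcal W_n=\bigl[\epsilon_n^{1+\frac1{10B}},\ \epsilon_n^{1-\frac1{10B}}\bigr].
\]

\begin{definition}
The solution $S$ is \emph{concentrated at $t_n$} if it exists up to $t_n$ and, with $\epsilon=\|S(t_n)\|$, satisfies:

(C1) $\|S(t)\|\leq C_*\epsilon$ for $t\leq t_n$;

(C2) $\|\Pi_{\mathbb R^2\setminus\mathcal B_n}S(t_n)\|\leq\epsilon^{3/2}$ and $\|\Pi_{|\xi|\leq k_n/2}S(t_n)\|\leq k_n^{C_2}\epsilon^2$;

(C3) $\int_{\mathcal B_n}R(t_n,\xi)\,d\xi\leq C_*k_n^{-1/2}\epsilon^2$.
\end{definition}

The constants $C_*$ and $C_2=C_2(B,m)$ are those produced in Step 3 below. The values assumed at earlier stages only affect how large $M$ and $k_0$ must be.

\begin{proposition}\label{prop:step}
Let $n\leq L$ and $\lambda^{1/2}\in\mathcal W_{L+1}$. Suppose that, for $n<j\leq L$, the solution is concentrated at $t_j$ and $\|S(t_j)\|\in\mathcal W_j$. Put $\epsilon=\|S(t_{n+1})\|$ if $n<L$, and $\epsilon=\lambda^{1/2}$ if $n=L$. Then $S$ is concentrated at $t_n$, the assumption of Proposition~\ref{prop:ap} holds up to $t_n$, and
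\begin{equation}\label{eq:step}
k^{-C}G\epsilon^2\leq\|S(t_n)\|\leq k^CG\epsilon^2.
\end{equation}
\end{proposition}
\proofheading{Proof}Put $\tilde\epsilon=G\epsilon^2$. Since $\epsilon\in\mathcal W_{n+1}$, we have $\epsilon_n^{6/5}\leq\tilde\epsilon\leq\epsilon_n^{4/5}$. We take $M$ so large that $k^C\leq\epsilon_n^{-1/20}$ for each of the finitely many exponents $C$ below.

\textit{Step 1: the upper bound.} Let $A(t)=\sup_{t'\leq t}\|S(t')\|$. In \eqref{eq:ap}, a time $t'\in I_j$ with $j\geq n+2$ contributes at most $C_*k_j^{2C_1}\epsilon_j^{9/10}\leq\epsilon$. For $t'\geq t_{n+2}$ the weight is at most $k_{n+1}^{2C_1}$. Hence on $I_n$,
\begin{equation}\label{eq:NA}
N\leq k^CA,\qquad\|f\|_{L^2}\leq k^CA^2,
\end{equation}
with exponents independent of $C_2$. If $n<L$, likewise $N\leq k^C\epsilon$ on $I_{n+1}$.

Assume as a bootstrap hypothesis that $A\leq k\epsilon+k^{C_3}\epsilon^2e^{\mu\hat t}$. Then $A\leq\epsilon_n^{2/3}\leq t^{3C_1}$ on $I_n$, so Proposition~\ref{prop:ap} applies. Since $k^{2C_3}\tilde\epsilon\leq1$, we get $\|f\|_{L^2}\leq k^C\epsilon^2e^{\mu\hat t}$ with $C$ independent of $C_3$. Frequencies with $\beta>0$ satisfy $|\xi|\leq k_{n+1}/2$. At time $t_{n+1}$ they have size at most $k^C\epsilon^2$, by (C2) or by \eqref{eq:seed}. Lemma~\ref{lem:mode}(i) and Minkowski's inequality now give
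\begin{equation}\label{eq:up}
\|S(t)\|\lesssim\|S(t_{n+1})\|\log^2k+k^C\epsilon^2e^{\mu\hat t}.
\end{equation}
For large $C_3$ this improves the hypothesis. So $S$ exists on $I_n$, and the upper bound in \eqref{eq:step} holds. If $n<L$, the same argument and (C2) give
\begin{equation}\label{eq:off}
\|\Pi_{\mathbb R^2\setminus\mathcal B_{n+1}}S(t)\|\lesssim k^C(\epsilon^{3/2}+\epsilon^2e^{\mu\hat t}).
\end{equation}

\textit{Step 2: the lower bound.} Take $J\geq3MB$ in Lemma~\ref{lem:M}. By \eqref{eq:NA} and \eqref{eq:up}, the integral of the last error term in \eqref{eq:M} is $O(k^C(\epsilon+\tilde\epsilon^2)\epsilon^2+k^{-J})$, which is $o(k^{-7}\epsilon^2)$.

Suppose first that $n=L$. By Lemma~\ref{lem:test}(iv) and \eqref{eq:seed}, $|\mathcal M(t_*)|\gtrsim\omega^{-1}t_*^3\lambda\geq k^{-7}\epsilon^2$. Here $\|S(t_*)\|\lesssim\epsilon^2$, so by \eqref{eq:up} the other terms in \eqref{eq:M} have integral $O(k^C\tilde\epsilon\epsilon^2)$. Hence $|\mathcal M(t_n)|\gtrsim k^{-7}\epsilon^2$.

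Now let $n<L$. We claim that
\begin{equation}\label{eq:source}
\mathcal M(t_n)=\tfrac14(1+o(1))\,\omega\epsilon^2.
\end{equation}
Initially $|\mathcal M(t_{n+2})|\lesssim\epsilon_{n+2}^{9/10}=o(\epsilon^2)$. On $I_{n+1}$ we have $\|S\|\lesssim\epsilon$ by (C1). This interval has length at most $k^{-2}$, and $\mu_{n+1}t_{n+1}\lesssim\log k$. Its contribution to $\mathcal M(t_n)$ is therefore $O((1+\omega t_n)\epsilon^2\log k)=o(\omega\epsilon^2)$. On $I_n$, \eqref{eq:up} gives
\[
\int_{I_n}\omega\mathsf w\|S\|^2dt\lesssim\omega\epsilon^2\bigl(\mu^{-1}\log^4k+k^C\tilde\epsilon\bigr)=o(\omega\epsilon^2).
\]

It remains to evaluate the first term of \eqref{eq:M} on $I_n$. Let $Z_0(\xi)=\chi_0(\xi/k_{n+1})Z(t_{n+1},\xi)$, where $\chi_0$ is a smooth cutoff supported in $\frac12\leq|\xi|\leq2$ and equal to one near the unit circle. By (C2), (C3) and \eqref{eq:rest}, $\|Z_0\|_{L^2}^2=(1+o(1))\epsilon^2$. Let $w^\circ(t)$ be the field whose Fourier transform is given by \eqref{eq:flat} with
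\[
q=-a^{1/4}\operatorname{Im}\bigl(e^{i\sqrt{|\xi|}\sigma(t)}Z_0(\xi)\bigr).
\]
Lemma~\ref{lem:mode}(iii), (C3) and \eqref{eq:off} give
\begin{equation}\label{eq:wo}
\|w-w^\circ\|_{L^2}\lesssim k^{-1}\epsilon+k^C\epsilon^2e^{\mu\hat t}.
\end{equation}

The field $w^\circ$ is localized at the origin. Indeed, its transform is obtained from that of $S(t_{n+1})$ by a bounded real-linear map whose $\xi$-gradient is $O(k_{n+1}^{-1/2})$, and $S(t_{n+1})$ is supported in $|x|\leq3k^{-2}$. Together with the decay $e^{|\xi|y}$ in the vertical direction, this gives $\||x|w^\circ\|_{L^2}\lesssim k^{-2}\epsilon$. On the other hand,
\[
k^{-1}\nabla^2\Theta=k\operatorname{diag}(-1,-1,2)+O(k^2|x|).
\]
By \eqref{eq:flat}, the vertical and horizontal parts of $w^\circ$ have the same $L^2$ norm. Using \eqref{eq:wo}, we conclude that
\[
\frac\ell k\int\nabla^2\Theta(w,w)\,dx=\frac k2\,\ell\,\|w^\circ\|_{L^2}^2+O\bigl(\mathsf w\epsilon^2+k^C(\epsilon+\tilde\epsilon)\epsilon^2\bigr).
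\]
Finally,
\[
\|w^\circ\|_{L^2}^2=\frac{\sqrt a}2\Bigl(\|Z_0\|_{L^2}^2-\operatorname{Re}\int e^{2i\sqrt{|\xi|}\sigma}Z_0^2\,d\xi\Bigr).
\]
Since $\sqrt a\,dt=d\sigma$, integration by parts shows that the oscillating part contributes $O(k\omega k_{n+1}^{-1/2}\epsilon^2)$. The remaining part is $\frac k4\|Z_0\|_{L^2}^2\int_{I_n}\ell\sqrt a\,dt$. Now \eqref{eq:ell} proves \eqref{eq:source}.

In both cases $|\mathcal M(t_n)|\lesssim G^{-1}\|S(t_n)\|$ yields the lower bound in \eqref{eq:step}.

\textit{Step 3: concentration.} Put $\epsilon'=\|S(t_n)\|$. By \eqref{eq:NA} and \eqref{eq:up}, $\|f\|_{L^2}\leq k^C(\epsilon^2+\epsilon^4e^{2\mu\hat t})$. Outside $\mathcal B_n$ we have $\beta\leq\frac9{10}\mu$, and $\beta=0$ for $|\xi|>k_{n+1}/2$. So Lemma~\ref{lem:mode}(i) gives, on $I_n$,
\[
\|\Pi_{\mathbb R^2\setminus\mathcal B_n}S\|\leq k^C\bigl(\epsilon+\epsilon^2G^{9/10}+\tilde\epsilon^2\bigr)\leq3k^C\tilde\epsilon^2\leq(\epsilon')^{3/2}.
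\]
Inside $\mathcal B_n$, the quantity $F$ of Lemma~\ref{lem:mode}(ii) has $L^2_\xi$ norm $O(k^C\tilde\epsilon^2)=o(k^{-1}\epsilon')$. That lemma gives (C1) and (C3) with $\epsilon'$, with a constant independent of the earlier stages. In particular $A(t_n)\lesssim\epsilon'$. For $|\xi|\leq k/2$ we have $\beta=0$. Lemma~\ref{lem:mode}(i) and \eqref{eq:NA} then give
\[
\|\Pi_{|\xi|\leq k/2}S(t_n)\|\lesssim\log^2k\,\bigl(\epsilon+k^C(\epsilon')^2\bigr),
\]
where $C$ is the exponent in \eqref{eq:NA}. As $\epsilon\leq(\epsilon')^2$, this proves (C2) with $C_2=C+1$. \proofqed

\subsection{Proof of Theorem~\ref{thm:main}}

Fix $L$. We construct nested compact intervals $\Lambda_{L+1}\supset\Lambda_L\supset\dots\supset\Lambda_0$ of parameters $\lambda$, starting with $\Lambda_{L+1}=\{\lambda:\lambda^{1/2}\in\mathcal W_{L+1}\}$. Suppose that on $\Lambda_{n+1}$ the hypotheses of Proposition~\ref{prop:step} hold, and that its amplitude $\epsilon$ takes the endpoints of $\Lambda_{n+1}$ to the two endpoints of $\mathcal W_{n+1}$.

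For $\lambda\in\Lambda_{n+1}$ the solutions exist up to $t_n$ and are uniformly bounded in $C^{m-2}$. By compactness and the uniqueness in Lemma~\ref{lem:local}, the number $\|S(t_n)\|$ depends continuously on $\lambda$. At the two endpoints $G\epsilon^2=\epsilon_n^{1\pm1/5}$. By \eqref{eq:step} and $k^C\leq\epsilon_n^{-1/20}$, the corresponding values of $\|S(t_n)\|$ lie on opposite sides of $\mathcal W_n$. Hence some subinterval $\Lambda_n$ is mapped onto $\mathcal W_n$, with endpoints going to endpoints. This completes the induction.

Choose $\lambda\in\Lambda_0$ and call the solution $S^L$. It exists on $[t_{L+1},T]$, is supported in $|x|\leq2t$, and satisfies
\[
N(t)\leq t^{C_1},\qquad\|S^L(t_n)\|\geq\epsilon_n^2\quad(0\leq n\leq L).
\]
The first bound controls the derivatives of order at most $m-2$, uniformly in $L$. As $L\to\infty$, the planar solutions of $a_L$ converge in $C^1$ to that of $a$. A subsequence of $S^L$ therefore converges in $C^{m-3}$, on every interval $[t_j,T]$, to an irrotational solution $S$ of \eqref{eq:pert}--\eqref{eq:pertbc} for the coefficient $a$.

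The derivatives of $S$ of order at most $m-3$ are $O(t^{C_1})$. So $S$ extends by zero to $t=0$ as a $C^{m-3}$ function, and this remains true when the flattening is undone. Adding $S$ to the planar solution, which Lemma~\ref{lem:planar} defines on both sides of $y=0$, gives a solution of class $C^{1,\alpha}$ with the same initial state. Its upper surface is $\bar\eta+\zeta$ with $\zeta\in C^{m-3}\subset C^r$, and its Taylor coefficient is $a+o(1)$. It is planar outside $|x|\leq2t$, a set contained in $B(x_*,3t)$. Finally $\|S(t_n)\|\geq\epsilon_n^2>0$ for every $n$, so the two solutions differ at each time $t_n$. Horizontal translation moves $x_*$ to any point of the upper surface. \proofqed

\end{document}
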